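\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\runin}[1]{\bigskip\noindent\textbf{\large #1.}}

\title{Half-delocalization in position space for eigenfunctions on hyperbolic manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

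\begin{document}
\maketitle

\begin{abstract}
We consider Laplace eigenfunctions of frequency $\lambda$ on a compact hyperbolic manifold of dimension $n$ and prove that a set of volume $\lambda^{-(n-1)/4-\eps}$ carries asymptotically at most half of their mass. We also halve the exponent in the Sogge--Zelditch lower bound for their $L^1$ norm, from $(n-1)/4$ to $(n-1)/8+\eps$. The proof combines an uncertainty principle for wave packets at the Ehrenfest time with a weighted decoupling inequality, which transfers delocalization from phase space to the manifold.
\end{abstract}

\section{Introduction}

How small can the region occupied by a high-frequency eigenfunction be? Let $M$ be a closed Riemannian manifold of dimension $n\ge2$ and let
\begin{equation}\label{eq_eigen}
-\Delta\psi=\lambda^2\psi,\qquad \norm{\psi}_{L^2}=1 .
\end{equation}
Two natural measures of the volume of this region are $\norm{\psi}_{L^1}^2$ and $e^{H(\psi)}$, where
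\[
H(\psi)=-\int_M|\psi|^2\log|\psi|^2\,d\Vol
\]
is the Shannon entropy of the position of the particle. Jensen's inequality relates the entropy to the $L^p$ norms:
\begin{equation}\label{eq_jensen}
\int_M|\psi|^p\,d\Vol\ \ge\ e^{(1-p/2)H(\psi)}\qquad\text{for all }p>0 .
\end{equation}
Applying \eqref{eq_jensen} first with $p$ slightly larger than $2$, together with Sogge's $L^p$ estimates \cite{Sog88}, and then with $p=1$, one finds that on every manifold
\begin{equation}\label{eq_universal}
H(\psi)\ge-\frac{n-1}{2}\log\lambda-C
\qquad\text{and}\qquad
\norm{\psi}_{L^1}\ge c\,\lambda^{-\frac{n-1}{4}} .
\end{equation}
The second bound is due to Sogge and Zelditch \cite{SZ11}. Both are attained on the round sphere by the highest weight spherical harmonics, which live in a tube of radius $\lambda^{-1/2}$ around a closed geodesic.

Such beams are unstable in negative curvature. There, Berry's random wave model \cite{Ber77} suggests that $\norm{\psi}_{L^1}\ge\lambda^{-\eps}$, and for hyperbolic surfaces this would follow from the sup norm conjecture of Iwaniec and Sarnak \cite{IS95}. Hezari and Rivi\`ere \cite{HR16} and Blair and Sogge \cite{BS18} improved the $L^1$ bound in \eqref{eq_universal} by a power of $\log\lambda$. Huang and Sogge \cite{HS25,HS24} showed that in negative curvature one gains $(\log\lambda)^N$ for every $N$. These works leave open how large a power of $\lambda$, if any, can be gained. We prove that on hyperbolic manifolds of every dimension one gains half of the distance between \eqref{eq_universal} and the expected bound.

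\subsection{Main results}

By a compact hyperbolic manifold we mean a closed connected manifold of constant sectional curvature $-1$. No arithmetic structure is assumed, and the results hold for all eigenfunctions.

\begin{theorem}\label{thm_entropy}
Let $M$ be a compact hyperbolic manifold of dimension $n\ge2$ and let $\eps>0$. If $\lambda$ is large enough, every solution of \eqref{eq_eigen} satisfies
\[
H(\psi)\ge-\Big(\frac{n-1}{4}+\eps\Big)\log\lambda
\qquad\text{and}\qquad
\norm{\psi}_{L^p}\ge\lambda^{-\left(\frac{n-1}{4}+\eps\right)\left(\frac1p-\frac12\right)}
\quad\text{for }0<p<2 .
\]
In particular, $\norm{\psi}_{L^1}\ge\lambda^{-\frac{n-1}{8}-\eps}$.
\end{theorem}

Theorem \ref{thm_entropy} is a consequence of the next statement. It has the shape of an uncertainty principle, although both sets lie in position space. We write $|E|$ for the volume of $E$.

\begin{theorem}\label{thm_two_sets}
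Let $M$ be a compact hyperbolic manifold of dimension $n\ge2$ and let $0<\eps\le1$. There is $C=C(M,\eps)$ such that, for every solution of \eqref{eq_eigen} with $\lambda\ge1$ and all measurable sets $E_1,E_2\subset M$,
\[
|E_1|\,|E_2|\le\lambda^{-\frac{n-1}{2}-\eps}
\quad\Longrightarrow\quad
\int_{E_1}|\psi|^2+\int_{E_2}|\psi|^2\le1+C\lambda^{-\frac{\eps}{15n}} .
\]
\end{theorem}

The two sets need not be disjoint. Taking them equal gives the following.

\begin{corollary}\label{cor_half}
On a compact hyperbolic manifold of dimension $n$, for every $\eps>0$, a set of volume at most $\lambda^{-\frac{n-1}{4}-\eps}$ carries at most $\frac12+o(1)$ of the mass of $\psi$ as $\lambda\to\infty$, uniformly in the set.
\end{corollary}

\begin{remark}
The sets may depend on $\psi$ and are not required to have any regularity. The choice $E=\{|\psi|>\lambda^{s}\}$, which can be intricate down to the wavelength $\lambda^{-1}$, is the one used to prove Theorem \ref{thm_entropy}.
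\end{remark}

To explain the proof, expand $\psi$ in a Parseval frame $(g_\nu)$ of wave packets of width $\lambda^{-1/2}$. A packet propagated for the time $\log\lambda$ has a very small overlap with every packet of the frame. Since $\psi$ is stationary, it follows that at least about half of its mass is carried by small coefficients. This is the only place where the curvature is used.

It remains to show that a superposition of many packets with small coefficients cannot live on a small set. Two things could go wrong. The beams generated by the packets could overlap heavily, and where they overlap, they could interfere and concentrate at scales below their common width. Our last theorem controls both effects on an arbitrary manifold. The frame $(g_\nu)$ and the smoothed spectral projector $S_\lambda$, which satisfies $S_\lambda\psi=\psi$, are defined in Section \ref{sec_packets}.

\begin{theorem}\label{thm_transfer}
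Let $M$ be any closed Riemannian manifold of dimension $n\ge2$ and let $0<\eps\le1$. Suppose that a sequence $c=(c_\nu)$ and a measurable set $E\subset M$ satisfy
\[
\norm{c}_{\ell^2}\le1\qquad\text{and}\qquad\norm{c}_{\ell^\infty}|E|\le\lambda^{-\frac{n-1}{2}-\frac14-\eps}.
\]
Then, for $\lambda$ large enough,
\[
\Big\Vert S_\lambda\sum_\nu c_\nu g_\nu\Big\Vert_{L^2(E)}\le C(M,\eps)\,\lambda^{-\frac{\eps}{5n}} .
\]
\end{theorem}

Informally, a superposition of $N$ beams of equal mass occupies at least the volume of $\sqrt N$ disjoint beams, whatever their phases.

\begin{remark}
We do not reach the expected bound $\norm{\psi}_{L^1}\ge\lambda^{-\eps}$, and Theorems \ref{thm_entropy} and \ref{thm_two_sets} are proved only in constant curvature. The following configuration indicates why a count of beams stops at $(n-1)/8$. Let $n$ be odd and suppose that $M$ contains a closed totally geodesic submanifold of dimension $(n+1)/2$. Its $\lambda^{-1/2}$-neighborhood has volume about $\lambda^{-(n-1)/4}$ and contains about $\lambda^{(n-1)/2}$ distinct beams, which is exactly the number required by the uncertainty principle.
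\end{remark}

\subsection{A panorama on the delocalization of eigenfunctions}

We recall the works closest to ours and the origin of the tools that we use.

\subsubsection{Delocalization in phase space}

Anantharaman \cite{Ana08} proved that semiclassical measures in negative curvature have positive Kolmogorov--Sinai entropy. Anantharaman and Nonnenmacher \cite{AN07} showed that in constant curvature this entropy is at least half of the maximal one. Their method applies the entropic uncertainty principle of Maassen and Uffink \cite{MU88} to an eigenfunction and its evolution at the Ehrenfest time, and the first half of our proof is a wave packet version of their idea. Bounds by one half on the mass of the localized part of an eigenstate were obtained for quantum cat maps by Faure and Nonnenmacher \cite{FN04} and Brooks \cite{Bro10}. We refer to \cite{Non26} for a recent survey, which includes the full support theorem of Dyatlov and Jin \cite{DJ18}.

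These results describe weak limits. They do not by themselves bound $H(\psi)$ or $\norm{\psi}_{L^1}$, since densities supported on sets of arbitrarily small volume can converge weakly to the volume measure. The same is true of small scale quantum ergodicity \cite{Han15,HR16}, which concerns balls of logarithmic radius. On regular graphs of large girth, Brooks and Lindenstrauss \cite{BL13} proved that no eigenvector concentrates on a small set of vertices. Corollary \ref{cor_half} is a high-frequency counterpart of their theorem.

\subsubsection{\texorpdfstring{$L^p$}{Lp} norms and Kakeya--Nikodym estimates}

For $p$ slightly above $2$, the $L^p$ norm of an eigenfunction is controlled by its largest mass in a tube of radius $\lambda^{-1/2}$; see Sogge \cite{Sog11}, Blair and Sogge \cite{BS17}, and Gao, Wu and Xi \cite{GWX25}. The available upper bounds on this mass in negative curvature are logarithmic \cite{BS18}. We do not improve them. For a lower bound in $L^1$, it is enough to know that the heavy tubes together do not carry all the mass.

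\subsubsection{Decoupling}

We rely on the $\ell^2$ decoupling theorem of Bourgain and Demeter \cite{BD15}. Proposition \ref{prop_decoupling} below is a weighted form of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW20}, also observed by Du and Zhang, which Iosevich, Liu and Xi \cite{ILX22} extended to manifolds. We include a proof of the form that we need. It freezes the coefficients scale by scale, as in \cite{PS07,BHS20}. The overlap of the beams is then bounded by a version of Bourgain's bush argument \cite{Bou91}.

\runin{Structure of the paper} Section \ref{sec_uncertainty} contains two Hilbert space inequalities. The wave packets and the operator $S_\lambda$ are introduced in Section \ref{sec_packets}. We prove Theorem \ref{thm_transfer} in Section \ref{sec_transfer} and the dispersive estimate in Section \ref{sec_dispersive}. Theorems \ref{thm_two_sets} and \ref{thm_entropy} are deduced in Section \ref{sec_proofs}.

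\runin{Conventions and notations} We set $h=\lambda^{-1}$ and $d=n-1$, and we always assume that $h$ is small. The Riemannian distance is denoted by $\phi(x,y)$. Constants may depend on $M$ and on the auxiliary parameters $\eps,\delta,N$, but never on $h$, $\psi$, the coefficients $c_\nu$ or the sets $E$. A quantity is $\CO(h^\infty)$ if it is $\CO(h^N)$ for every $N$. A function is $\CO(A)$ in $C^\infty$ if it and each of its derivatives are $\CO(A)$.

\section{Uncertainty inequalities for an eigenvector}\label{sec_uncertainty}

In this section $\psi$ is a unit vector of a Hilbert space. The first lemma is in the spirit of the inequality of Landau and Pollak \cite{LP61}. It says that if the evolution makes two parts of an eigenvector almost orthogonal, then their masses add up to at most about one.

\begin{lemma}\label{lem_uncertainty}
Let $U$ be a normal operator with $U\psi=z\psi$, and suppose that $|z|\ge1-\eta$ and $\norm U\le1+\eta$ for some $\eta\ge0$. Let $0\le B_1,B_2\le1$ be self-adjoint operators. Then
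\[
\sprod{B_1\psi}{\psi}+\sprod{B_2\psi}{\psi}\le1+2|\sprod{UB_1\psi}{B_2\psi}|+4\eta .
\]
\end{lemma}

\begin{proof}
Write $B_i\psi=m_i\psi+v_i$ with $m_i=\sprod{B_i\psi}{\psi}$ and $v_i\perp\psi$. Since $B_i^2\le B_i$, we have $\norm{v_i}^2\le m_i(1-m_i)$. As $U$ is normal, it preserves $\psi^\perp$, so that
\[
\sprod{UB_1\psi}{B_2\psi}=z\,m_1m_2+\sprod{Uv_1}{v_2}.
\]
Put $a=\sqrt{m_1m_2}$ and $b=\sqrt{(1-m_1)(1-m_2)}$. We obtain $|\sprod{UB_1\psi}{B_2\psi}|\ge a(a-b)-2\eta$. Finally $m_1+m_2-1=a^2-b^2$, which is either nonpositive or at most $2a(a-b)$.
\end{proof}

The second lemma compares the mass on a set with the mass of the large wave packet coefficients.

\begin{lemma}\label{lem_comparison}
Let $\norm S\le1$ and $S^*\psi=\psi$. Let $\Pi$ be an orthogonal projection and $0\le B\le1$. Then
\[
\norm{\Pi\psi}^2\le\sprod{B\psi}{\psi}+2\norm{\Pi S(1-B)\psi}.
\]
\end{lemma}

\begin{proof}
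Let $m=\sprod{B\psi}{\psi}$ and $u=S(1-B)\psi$. Then $\sprod u\psi=1-m$ and $\norm u^2\le1-m$. Hence
\[
1-m\le\norm{\Pi u}+\norm u\,\norm{(1-\Pi)\psi}\le\norm{\Pi u}+\tfrac12(1-m)+\tfrac12\big(1-\norm{\Pi\psi}^2\big),
\]
which is the claim.
\end{proof}

\section{Wave packets on a manifold}\label{sec_packets}

Here and in Section \ref{sec_transfer}, $M$ is an arbitrary closed Riemannian manifold.

\subsection{A Parseval frame}

Cover $M$ by finitely many geodesic balls $V_i$ of radius smaller than the injectivity radius, and identify each of them with an open subset of $\R^n$. Write $d\Vol=J_i(y)\,dy$ on $V_i$. Choose real functions $\vartheta_i\in C_c^\infty(V_i)$ and $g\in C_c^\infty((-1,1)^n)$ with
\[
\sum_i\vartheta_i^2=1\qquad\text{and}\qquad\sum_{k\in\Z^n}g(\cdot-k)^2=1 .
\]
For $\nu=(i,y_\nu,\eta_\nu)$ with $y_\nu,\eta_\nu\in h^{1/2}\Z^n$, define
\[
g_\nu(y)=(2\pi)^{-n/2}h^{-n/4}\,\vartheta_i(y)J_i(y)^{-1/2}\,g\Big(\frac{y-y_\nu}{h^{1/2}}\Big)\,e^{iy\cdot\eta_\nu/h}.
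\]
We keep only the indices for which $g_\nu\ne0$. Parseval's identity on cubes of side $2\pi h^{1/2}$ gives $\sum_\nu|\sprod f{g_\nu}|^2=\norm f^2$ for every $f\in L^2(M)$. Consequently,
\begin{equation}\label{eq_frame}
f=\sum_\nu\sprod f{g_\nu}g_\nu
\qquad\text{and}\qquad
\Big\Vert\sum_\nu c_\nu g_\nu\Big\Vert_{L^2}\le\norm c_{\ell^2}.
\end{equation}
For any set $\CW$ of indices, the operator $B_\CW=\sum_{\nu\in\CW}\sprod{\cdot}{g_\nu}g_\nu$ satisfies $0\le B_\CW\le1$.

\begin{lemma}\label{lem_packet}
Let $a$ and the real function $\Phi$ be $\CO(1)$ in $C^\infty$ on the cube $y_\nu+[-h^{1/2},h^{1/2}]^n$, with no bound required on $\Phi$ itself. Then for every $N$,
\[
\Big|\int e^{i\Phi/h}a\,g_\nu\,d\Vol\Big|\le C_Nh^{n/4}\big(1+h^{-1/2}|\partial\Phi(y_\nu)+\eta_\nu|\big)^{-N}.
\]
\end{lemma}

\begin{proof}
Set $y=y_\nu+h^{1/2}w$. Up to a constant, the total phase is $h^{-1/2}w\cdot(\partial\Phi(y_\nu)+\eta_\nu)$ plus a function of $w$ which is $\CO(1)$ in $C^\infty$. The integral is therefore $h^{n/4}$ times a value of the Fourier transform of a function supported in $[-1,1]^n$ and $\CO(1)$ in $C^\infty$.
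\end{proof}

The same proof applies to a product of two packets in $2n$ variables.

\subsection{The smoothed spectral projector}

Fix a small $r_0>0$ and a function $\beta_0\in C_c^\infty((r_0,2r_0))$ with $\beta_0\ge0$ and $\int\beta_0=1$. Let
\[
S_\lambda=\int\beta_0(t)\,e^{it(\lambda-\sqrt{-\Delta})}\,dt .
\]
Then $\norm{S_\lambda}\le1$, and $S_\lambda\psi=S_\lambda^*\psi=\psi$ for every solution of \eqref{eq_eigen}. By \cite[lem.~5.1.3]{Sog17}, see also \cite[thm.~4]{BGT07},
\begin{equation}\label{eq_kernel}
S_\lambda f(x)=h^{-d/2}\int_Me^{i\phi(x,y)/h}a(x,y)f(y)\,d\Vol(y)+R_\lambda f(x),
\end{equation}
where $\norm{R_\lambda}_{L^2\to L^2}=\CO(h^\infty)$. The amplitude $a$ is $\CO(1)$ in $C^\infty$ and is supported in $\{r_1\le\phi\le r_2\}$, with $r_1>0$ and $r_2$ smaller than the injectivity radius. On this set the mixed Hessian $\partial_x\partial_y\phi$ has rank $d$, and its two kernels are tangent to the geodesic joining $x$ and $y$.

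\section{From wave packets to position space}\label{sec_transfer}

This section is devoted to the proof of Theorem \ref{thm_transfer}.

\subsection{Reduction to a layer of beams}

We may treat one chart $V_i$ at a time, and we may ignore $R_\lambda$ by \eqref{eq_frame}. Consider a pair of points at distance between $r_1$ and $r_2$, the second of which lies in $V_i$. Choose coordinates $x=(t,z)\in\R\times\R^d$ near the first point such that the geodesic joining the pair is transverse to $\{t=\text{const}\}$. Near the second point, one of the coordinates of $V_i$, say $y_j$, has the same property, and we write $y=(y_j,y')$. The $d\times d$ matrix $\partial_z\partial_{y'}\phi$ is then invertible.

After a finite partition of unity, we may thus assume that $a$ is supported in a fixed compact subset of a product $\Omega\times\Omega'$ of small coordinate cubes, on which $\partial_z\partial_{y'}\phi$ is close to a fixed invertible matrix. In particular,
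\begin{align}
|\partial_x\phi(x,y)-\partial_x\phi(x,\tilde y)|&\ge C^{-1}|y-\tilde y|&&\text{if }y_j=\tilde y_j,\label{eq_nondeg1}\\
|\partial_y\phi(x,y)-\partial_y\phi(\tilde x,y)|&\ge C^{-1}|x-\tilde x|&&\text{if }t=\tilde t.\label{eq_nondeg2}
\end{align}
Define the \emph{beam} $u_\nu$ and the \emph{tube} $T_\nu(\rho)$ by
\begin{gather*}
u_\nu(x)=h^{-\frac14-\frac d2}\int e^{i\phi(x,y)/h}a(x,y)g_\nu(y)\,d\Vol(y),\\
T_\nu(\rho)=\{x\in\Omega:\ |\partial_y\phi(x,y_\nu)+\eta_\nu|\le\rho\}.
\end{gather*}
The function to be estimated is $h^{1/4}\sum_\nu c_\nu u_\nu$. Lemma \ref{lem_packet} gives
\begin{equation}\label{eq_beam}
|u_\nu(x)|\le C_Nh^{-d/4}\big(1+h^{-1/2}|\partial_y\phi(x,y_\nu)+\eta_\nu|\big)^{-N}.
\end{equation}
We discard the indices for which $u_\nu=0$. We also discard those for which $|\eta_\nu|$ exceeds a large constant, since they contribute $\CO(h^\infty)$. There remain $\CO(h^{-n})$ indices, and the corresponding packets are supported in $\Omega'$. By \eqref{eq_nondeg2}, the tube $T_\nu(\rho)$ meets each slice $\{t=\text{const}\}$ in a set of diameter at most $C\rho$. In particular $|T_\nu(\rho)|\le C\rho^d$.

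A \emph{layer} is the set of indices for which the $j$-th coordinate of $y_\nu$ has a given value. There are $\CO(h^{-1/2})$ layers. Until Section \ref{subsec_sum}, we fix one layer, a sequence $c$ supported on it, and we put
\[
u=\sum_\nu c_\nu u_\nu .
\]

\begin{lemma}\label{lem_slice}
For every $t$, we have $\norm{u(t,\cdot)}_{L^2(dz)}\le C\norm c_{\ell^2}$.
\end{lemma}

\begin{proof}
The function $f=\sum c_\nu g_\nu$ is supported in a slab in which $y_j$ varies by at most $2h^{1/2}$. For fixed $t$ and $y_j$, the operator with kernel $h^{-d/2}e^{i\phi/h}a$ is uniformly bounded from $L^2(dy')$ to $L^2(dz)$. This is H\"ormander's theorem \cite[thm.~2.1.1]{Sog17}, which applies because $\partial_z\partial_{y'}\phi$ is invertible. Hence, by the Cauchy--Schwarz inequality and \eqref{eq_frame},
\[
\norm{u(t,\cdot)}_{L^2}\le Ch^{-1/4}\int\norm{f(y_j,\cdot)}_{L^2}\,dy_j\le C\norm f_{L^2}\le C\norm c_{\ell^2}.\qedhere
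\]
\end{proof}

Fix $0<\delta\le1/10$ and an integer $K\in[h^{-\delta},2h^{-\delta}]$. Set
\[
\theta_k=K^kh^{1/2},\qquad\rho_k=(k+1)Kh^{1/2}.
\]
Let $L$ be the largest integer with $\theta_L\le K^{-1}$, so that $2\le L\le1/(2\delta)$, and let $\rho=\rho_L$. Note that $\rho\le CKh^{1/2}$ and that $u_\nu=\CO(h^\infty)$ outside $T_\nu(\rho_0)$. The overlap of the beams is measured by
\[
D(x)=\sum_\nu|c_\nu|^2\,\one_{T_\nu(\rho)}(x).
\]

\subsection{A weighted decoupling inequality}

In the rest of this section $p=2(d+2)/d$, so that $1-2/p=2/(n+1)$. We use the following form of \cite[thm.~1.1]{BD15}. It reduces to the original statement by a linear change of variables and a splitting into boundedly many subfamilies.

\begin{theorem}[Bourgain--Demeter]\label{thm_BD}
Let $C_1\ge1$ and let $q$ be a definite quadratic form on $\R^d$ with $C_1^{-1}|\zeta|^2\le|q(\zeta)|\le C_1|\zeta|^2$. Let $(\zeta_\alpha)$ be a family of points of the ball $B(0,C_1)$, at most $C_1$ of which lie in any ball of radius $K^{-1}$. Suppose that $F_\alpha\in L^p(\R^{1+d})$ has its Fourier transform supported in
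\[
\big\{(\sigma,\zeta):\ |\zeta-\zeta_\alpha|\le C_1K^{-1},\ |\sigma-q(\zeta)|\le C_1K^{-2}\big\}.
\]
Then, for every $\delta>0$,
\[
\Big\Vert\sum_\alpha F_\alpha\Big\Vert_{L^p}\le C(d,C_1,\delta)\,K^\delta\Big(\sum_\alpha\norm{F_\alpha}_{L^p}^2\Big)^{1/2}.
\]
\end{theorem}

The next proposition says that interference seldom makes $|u|^2$ much larger than the incoherent sum $h^{-d/2}D$.

\begin{proposition}\label{prop_decoupling}
There is $C_0$, depending only on $n$, such that for $c\neq0$
\[
\int_\Omega|u|^p\,\big(D+h^n\norm c_{\ell^2}^2\big)^{1-\frac p2}\le Ch^{-C_0\delta}\,h^{-\frac d2\left(\frac p2-1\right)}\norm c_{\ell^2}^2 .
\]
\end{proposition}

\begin{proof}
Remove the indices with $c_\nu=0$. For $0\le k\le L$, a \emph{block of level $k$} is a nonempty set $\tau$ consisting of all the indices for which $y'_\nu$ lies in a given cube $\theta_k(l+[0,1)^d)$, with $l\in\Z^d$. A block of level $k\ge1$ is the disjoint union of at most $K^d$ blocks $\tau'$ of level $k-1$, called its children. For $\tau$ of level $k$, put
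\begin{gather*}
u_\tau=\sum_{\nu\in\tau}c_\nu u_\nu,\qquad e_\tau=\sum_{\nu\in\tau}|c_\nu|^2,\\
W_\tau=\sum_{\nu\in\tau}|c_\nu|^2\big(\one_{T_\nu(\rho_k)}+h^n\big),\qquad
I_\tau=\int_\Omega|u_\tau|^pW_\tau^{1-\frac p2}.
\end{gather*}

\emph{Step 1: level zero.} In a block of level $0$, the point $y_\nu$ is fixed and only $\eta_\nu$ varies. Let $\omega_\nu(x)$ be the decaying factor in \eqref{eq_beam}. If $N$ is large, then $\sum_{\nu\in\tau}\omega_\nu\le C$ and $\omega_\nu\le\one_{T_\nu(\rho_0)}+h^n$. The Cauchy--Schwarz inequality gives $|u_\tau|^2\le Ch^{-d/2}W_\tau$, and therefore
\begin{equation}\label{eq_level0}
I_\tau\le Ch^{-dp/4}\int_\Omega W_\tau\le CK^dh^{-\frac d2\left(\frac p2-1\right)}e_\tau .
\end{equation}

\emph{Step 2: the extreme levels.} Since $W_\tau\ge W_{\tau'}$ and $p>2$, H\"older's inequality gives
\begin{equation}\label{eq_trivial}
I_\tau\le K^{d(p-1)}\sum_{\tau'}I_{\tau'}.
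\end{equation}
We use this at levels $1$ and $2$. There are $\CO(K^{2d})$ blocks of level $L$, so in the same way the integral in the proposition is at most $CK^{2d(p-1)}$ times the sum of $I_\tau$ over these blocks.

We claim that for a block of level $3\le k\le L$,
\begin{equation}\label{eq_step}
I_\tau\le CK^{p\delta}\sum_{\tau'}I_{\tau'}+\CO(h^\infty)\,e_\tau .
\end{equation}
As $L\le1/(2\delta)$ and $K^L\le h^{-1/2}$, the proposition follows from \eqref{eq_level0}, \eqref{eq_trivial} and \eqref{eq_step}. It remains to prove the claim.

\emph{Step 3: boxes adapted to a block.} Let $\theta=\theta_k$, so that $K^3h^{1/2}\le\theta\le K^{-1}$. Let $y_\tau$ be one of the points $y_\nu$ with $\nu\in\tau$. All the packets of $\tau$ are supported within $C\theta$ of $y_\tau$. On $\Omega$ we use geodesic polar coordinates $(r,\omega)$ centered at $y_\tau$, with $\omega$ in a chart of the sphere. Set
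\[
\ell=hK^3\theta^{-2},\qquad\text{so that}\qquad\ell\le K^{-3}\quad\text{and}\quad\theta\ell\le h^{1/2}.
\]
Take translates $\chi_Q\ge0$ of a rescaled bump function with $\sum_Q\chi_Q^p=1$, where $\chi_Q$ is supported in a box $Q$ of side $2\ell$ in $r$ and $2\theta\ell$ in $\omega$. We consider only the boxes that meet the $x$-support of $a$. They are contained in $\Omega$ and their number is polynomial in $h^{-1}$.

The covector $\partial_y\phi(x,y_\tau)$ does not depend on $r$. Hence $\partial_r\partial_y\phi(x,y_\nu)=\CO(\theta)$ for $\nu\in\tau$, and $\partial_y\phi(x,y_\nu)$ varies on $Q$ by at most $C\theta\ell\le\rho_k-\rho_{k-1}$. A box that meets $T_\nu(\rho_{k-1})$ is therefore contained in $T_\nu(\rho_k)$. Setting $w_{\tau'}=\sup_QW_{\tau'}$, we obtain
\begin{equation}\label{eq_weights}
\sum_{\tau'}w_{\tau'}\le\inf_QW_\tau .
\end{equation}

\emph{Step 4: decoupling on a box.} Let $|y-y_\tau|\le C\theta$ and $\phi_y=\phi(\cdot,y)$. Then $\phi_y-r=\CO(\theta)$ in $C^\infty$. By the Gauss lemma, the eikonal equation reads $(\partial_r\phi_y)^2+G_x(\partial_\omega\phi_y)=1$, where $G_x$ is a positive definite quadratic form depending smoothly on $x$. Thus
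\begin{equation}\label{eq_eikonal}
\partial_r\phi_y-1=-\frac{G_x(\partial_\omega\phi_y)}{1+\partial_r\phi_y}=\CO(\theta^2)\quad\text{in }C^\infty.
\end{equation}
Let $x_Q=(r_Q,\omega_Q)$ be the center of $Q$. Write $x=(r_Q+\ell s,\omega_Q+\theta\ell v)$ and $h^{-1}(\phi_y-r)=K^3\Psi_y(s,v)$. By the choice of $\ell$,
\[
\partial_s\Psi_y=\theta^{-2}(\partial_r\phi_y-1),\qquad\partial_v\Psi_y=\theta^{-1}\partial_\omega\phi_y .
\]
Both right-hand sides are $\CO(1)$ in $C^\infty$ as functions of $x$. The derivatives of $\Psi_y$ of order at least two are therefore $\CO(\ell)=\CO(K^{-3})$. Moreover, \eqref{eq_eikonal} and $\theta^2\le K^{-2}$ give
\[
\nabla\Psi_y(0)=\big(q(\zeta_y)+\CO(K^{-2}),\ \zeta_y\big),
\qquad\text{where}\quad q=-\tfrac12G_{x_Q},\quad\zeta_y=\theta^{-1}\partial_\omega\phi_y(x_Q).
\]
So $\chi_Q\,a(\cdot,y)e^{i(\phi_y-r)/h}$, as a function of $(s,v)$, is a plane wave of frequency $K^3\nabla\Psi_y(0)$ times a function supported in $[-1,1]^n$ and $\CO(1)$ in $C^\infty$. Restricting its Fourier transform to the ball of radius $K$ around this frequency changes it by $\CO(h^\infty)$ in $L^2\cap L^\infty$.

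We now integrate in $y$ against $\sum_{\nu\in\tau'}c_\nu g_\nu$. On the support of this function, $|\zeta_y-\zeta_{y_{\tau'}}|\le CK^{-1}$. By \eqref{eq_nondeg1} and the eikonal equation, $|\zeta_{y_{\tau'}}-\zeta_{y_{\tau''}}|\ge C^{-1}\theta^{-1}|y_{\tau'}-y_{\tau''}|$, so a ball of radius $K^{-1}$ contains boundedly many of the points $\zeta_{y_{\tau'}}$. After a dilation by $K^3$, and up to errors $\CO(h^\infty)e_\tau^{1/2}$ in $L^p$, the functions $\chi_Qe^{-ir/h}u_{\tau'}$ thus satisfy the hypotheses of Theorem \ref{thm_BD}. We conclude that
\begin{equation}\label{eq_box}
\norm{\chi_Qu_\tau}_{L^p}\le CK^\delta\Big(\sum_{\tau'}\norm{\chi_Qu_{\tau'}}_{L^p}^2\Big)^{1/2}+\CO(h^\infty)\,e_\tau^{1/2}.
\end{equation}

\emph{Step 5: inserting the weights.} H\"older's inequality gives
\[
\Big(\sum_{\tau'}\norm{\chi_Qu_{\tau'}}_{L^p}^2\Big)^{p/2}\le\Big(\sum_{\tau'}w_{\tau'}\Big)^{\frac p2-1}\sum_{\tau'}w_{\tau'}^{1-\frac p2}\norm{\chi_Qu_{\tau'}}_{L^p}^p .
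\]
We combine this with \eqref{eq_weights} and \eqref{eq_box}. Using $W_{\tau'}\le w_{\tau'}$ on $Q$, and $W_\tau\ge h^ne_\tau$ for the error term, we get
\[
\int\chi_Q^p|u_\tau|^pW_\tau^{1-\frac p2}\le CK^{p\delta}\sum_{\tau'}\int\chi_Q^p|u_{\tau'}|^pW_{\tau'}^{1-\frac p2}+\CO(h^\infty)\,e_\tau .
\]
Summing over $Q$ proves \eqref{eq_step}.
\end{proof}

\subsection{The region of large overlap}

Two points lie on essentially one tube. We deduce from this that little mass sits where the overlap is large.

\begin{proposition}\label{prop_bush}
Suppose that $\norm c_{\ell^2}\le1$ and $\norm c_{\ell^\infty}\le\mu$. Let $A\ge1$ and $Z=\{x\in\Omega:D(x)>A\mu\}$. Then
\[
\int_Z|u|^2\le CK^nA^{-1/n}+\CO(h^\infty).
\]
\end{proposition}

\begin{proof}
Let $Z_t$ be the intersection of $Z$ with the slice of first coordinate $t$. Let $\CW_t$ be the set of indices for which $T_\nu(\rho)$ meets $Z_t$. The other beams are $\CO(h^\infty)$ on $Z_t$. We apply Lemma \ref{lem_slice} to the restriction of $c$ to $\CW_t$, and then the Cauchy--Schwarz inequality in $\nu$. Up to $\CO(h^\infty)$, this gives
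\begin{equation}\label{eq_two_times}
\int_Z|u|^2\le C\sum_\nu|c_\nu|^2\,\big|\{t:\nu\in\CW_t\}\big|
\le C\Big(\iint\sum_{\nu\in\CW_t\cap\CW_{t'}}|c_\nu|^2\,dt\,dt'\Big)^{1/2}.
\end{equation}

Let $C_2\rho$ bound the diameter of the intersection of a tube with a slice. Choose a maximal subset $X_t\subset Z_t$ whose points are more than $C_2\rho$ apart. Each tube contains at most one point of $X_t$, so $\sum_{x\in X_t}D(x)\le1$ and $\#X_t\le(A\mu)^{-1}$. By maximality, for each $\nu\in\CW_t$ the enlarged tube $T_\nu(C\rho)$ contains a point of $X_t$.

Let $0<\sigma\le1$ and $|t-t'|\ge\sigma$. Fix $x\in X_t$ and $x'\in X_{t'}$. We count the indices of the layer for which $T_\nu(C\rho)$ contains both points. For such an index, the directions from $y_\nu$ to $x$ and to $x'$ differ by $\CO(\rho)$. Hence $x'$ lies within $\CO(\rho)$ of the geodesic through $y_\nu$ and $x$. Applying $\exp_x^{-1}$, we see that the unit vector $\nabla_x\phi(x,y_\nu)$ is within $\CO(\rho/\sigma)$ of one of the two unit vectors tangent at $x$ to the geodesic through $x$ and $x'$. By \eqref{eq_nondeg1}, this leaves $\CO((K/\sigma)^d)$ choices for $y_\nu$. For each of them, the condition $x\in T_\nu(C\rho)$ leaves $\CO(K^n)$ choices for $\eta_\nu$. Since $|c_\nu|\le\mu$, we find
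\[
\sum_{\nu\in\CW_t\cap\CW_{t'}}|c_\nu|^2\le C(A\mu)^{-2}\,K^{d+n}\sigma^{-d}\,\mu^2\le CK^{2n}A^{-2}\sigma^{-d}.
\]
The pairs with $|t-t'|<\sigma$ contribute $\CO(\sigma)$ to the double integral in \eqref{eq_two_times}. The choice $\sigma=A^{-2/n}$ concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm_transfer}}\label{subsec_sum}

We may assume $|E|>0$. Set $\mu=h^{d/2+\eps}/|E|$, so that the hypothesis reads $\norm c_{\ell^\infty}\le h^{1/4}\mu$.

Consider first a sequence supported on one layer, with $\ell^2$ norm at most $1$ and $\ell^\infty$ norm at most $\mu$. Apply Proposition \ref{prop_bush} with $A=h^{-\eps/2}$. Outside $Z$ we have $D\le A\mu$, so H\"older's inequality and Proposition \ref{prop_decoupling} give
\begin{align*}
\int_{E\setminus Z}|u|^2&\le|E|^{1-\frac2p}\Big(\int_{\Omega\setminus Z}|u|^p\Big)^{2/p}\\
&\le Ch^{-C_0\delta}\Big(|E|\,(A\mu+h^n)\,h^{-d/2}\Big)^{\frac2{n+1}}
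\le Ch^{\frac{\eps}{n+1}-C_0\delta}.
\end{align*}
The integral over $Z$ is $\CO(h^{\frac\eps{2n}-n\delta})$. Choosing $\delta$ small in terms of $\eps$ and $n$, we obtain
\begin{equation}\label{eq_one_layer}
\norm u_{L^2(E)}\le Ch^{\frac\eps{5n}}.
\end{equation}

Now let $c$ be as in the theorem, and let $c^{(l)}$ be its restriction to the $l$-th layer. Put $A_l=\max(\norm{c^{(l)}}_{\ell^2},h^{1/4})$. Then \eqref{eq_one_layer} applies to $c^{(l)}/A_l$. There are $\CO(h^{-1/2})$ layers, so the Cauchy--Schwarz inequality gives $\sum_lA_l\le Ch^{-1/4}$. Therefore
\[
\Big\Vert h^{1/4}\sum_\nu c_\nu u_\nu\Big\Vert_{L^2(E)}\le Ch^{1/4}\sum_lA_l\,h^{\frac\eps{5n}}\le Ch^{\frac\eps{5n}},
\]
which proves the theorem. \qed

\section{Hyperbolic dispersive estimate}\label{sec_dispersive}

From now on $M=\Gamma\backslash\HH^n$ is a compact hyperbolic manifold and $T=\log\lambda$. Fix $\beta\in C_c^\infty((-1,1))$ with $\beta\ge0$ and $\int\beta=1$, and set
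\[
F(t)=e^{i\lambda|t|}\beta(|t|-T),\qquad
m(s)=\int_\R F(t)e^{-its}\,dt,\qquad
U=m\Big(\sqrt{-\Delta-d^2/4}\Big).
\]
The function $m$ is even and entire, so $U$ is a well-defined normal operator. It propagates the frequencies close to $\lambda$ for the time $T$. We have
\[
m(s)=\int\beta(t-T)e^{i(\lambda-s)t}\,dt+\int\beta(t-T)e^{i(\lambda+s)t}\,dt .
\]
Hence $|m(s)|\le1+\CO(h^\infty)$ for real $s$, and $m(s)=\CO(h^\infty)$ for $s\in i[0,d/2]$. Since $\sqrt{\lambda^2-d^2/4}=\lambda+\CO(h)$, every solution of \eqref{eq_eigen} satisfies
\begin{equation}\label{eq_U}
U\psi=\big(1+\CO(h^{1/2})\big)\psi,\qquad\text{and}\qquad\norm U\le1+\CO(h^\infty).
\end{equation}

\begin{proposition}\label{prop_dispersive}
For all indices $\nu,\nu'$, we have $|\sprod{Ug_\nu}{g_{\nu'}}|\le Ch^{n/2}$.
\end{proposition}

\subsection{The kernel on the universal cover}

In this section $\phi$ denotes the distance in $\HH^n$. The Schwartz kernel of $U$ is $\sum_{\gamma\in\Gamma}k(\phi(x,\gamma y))$, where $k$ is the inverse Abel transform of $F$. It is given, see for instance \cite{AP09}, by
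\begin{align*}
k(r)&=c_n\Big(-\frac1{\sinh r}\,\partial_r\Big)^{d/2}F(r)&&\text{for $n$ odd},\\
k(r)&=c_n\int_r^\infty\frac{\sinh t}{\sqrt{\cosh t-\cosh r}}\Big(-\frac1{\sinh t}\,\partial_t\Big)^{n/2}F(t)\,dt&&\text{for $n$ even}.
\end{align*}

\begin{lemma}\label{lem_kernel}
The function $k$ vanishes for $r\ge T+1$, and $k(r)=e^{ir/h}b(r)+\CO(h^\infty)$, where $b$ is supported in $[T-3,T+1]$ and is $\CO(1)$ in $C^\infty$.
\end{lemma}

\begin{proof}
On $[T-1,T+1]$, the function $\lambda/\sinh t$ is $\CO(1)$ in $C^\infty$ because $e^T=\lambda$. By induction on $j$, for $t>0$,
\[
\Big(-\frac1{\sinh t}\,\partial_t\Big)^jF(t)=e^{i\lambda t}b_j(t),
\]
with $b_j$ supported in $[T-1,T+1]$ and $\CO(1)$ in $C^\infty$. This settles the case of odd $n$.

Let $n$ be even. If $r\le T-2$, the factor $\sinh t\,(\cosh t-\cosh r)^{-1/2}$ is $\CO(\lambda^{1/2})$ in $C^\infty$ on the support of $b_{n/2}$. Repeated integration by parts gives $k(r)=\CO(h^\infty)$. If $T-3\le r\le T+1$, we put $t=r+s$ and use $\cosh t-\cosh r=2\sinh(r+s/2)\sinh(s/2)$. This gives
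\[
k(r)=\lambda^{1/2}e^{i\lambda r}\int_0^\infty e^{i\lambda s}s^{-1/2}\,\tilde b(r,s)\,ds,
\]
where $\tilde b$ is $\CO(1)$ in $C^\infty$ and vanishes for $r+s\ge T+1$. Split the integral at $s=1/\lambda$ and integrate by parts once in the second piece. The integral and all its $r$-derivatives are then seen to be $\CO(\lambda^{-1/2})$. A smooth cutoff in $r$ joins the two ranges.
\end{proof}

\subsection{Proof of Proposition \ref{prop_dispersive}}

Lift each chart $V_i$ to $\HH^n$ once and for all. Let $x_0$ and $y_0$ be the lifts of $y_{\nu'}$ and $y_\nu$, and write $\phi_\gamma(x,y)=\phi(x,\gamma y)$. Only $\CO(e^{dT})$ elements $\gamma$ contribute to the kernel, so by Lemma \ref{lem_kernel},
\[
\sprod{Ug_\nu}{g_{\nu'}}=\sum_{\gamma}\iint e^{i\phi_\gamma(x,y)/h}\,b(\phi_\gamma(x,y))\,g_\nu(y)\overline{g_{\nu'}(x)}\,d\Vol(x)\,d\Vol(y)+\CO(h^\infty).
\]
The sum may be restricted to the $\gamma$ with $|\phi_\gamma(x_0,y_0)-T|\le4$.

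In the hyperboloid model, $\cosh\phi_\gamma$ is the restriction of a bilinear form whose norm is $\CO(\cosh\phi_\gamma)$, as $x$ and $y$ stay in a fixed compact set. All the derivatives of $\phi_\gamma$ of positive order are therefore bounded, uniformly in these $\gamma$. By Lemma \ref{lem_packet} in $2n$ variables, the term of index $\gamma$ is at most $C_Nh^{n/2}(1+R_\gamma)^{-N}$, where
\[
R_\gamma=h^{-1/2}\big(|\partial_x\phi_\gamma(x_0,y_0)-\eta_{\nu'}|+|\partial_y\phi_\gamma(x_0,y_0)+\eta_\nu|\big).
\]
It is thus enough to prove that, for $R\ge1$, at most $CR^{4d}$ of these elements satisfy $R_\gamma\le R$. The proposition then follows by a dyadic summation with $N>4d$.

Let $x_\gamma$ be the point at distance $T/2$ from $x_0$ in the direction of $\gamma y_0$. Let $y_\gamma$ be the point at distance $T/2$ from $y_0$ in the direction of $\gamma^{-1}x_0$. The points $x_\gamma$ and $\gamma y_\gamma$ both lie on the segment $[x_0,\gamma y_0]$, and $\phi(x_\gamma,\gamma y_\gamma)\le4$.

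Suppose that $R_\gamma\le R$ and $R_{\gamma'}\le R$. The directions from $x_0$ to $x_\gamma$ and to $x_{\gamma'}$ make an angle $\alpha\le CRh^{1/2}$. By hyperbolic trigonometry,
\[
\sinh\frac{\phi(x_\gamma,x_{\gamma'})}2=\sinh\frac T2\,\sin\frac\alpha2\le CR,
\]
so $\phi(x_\gamma,x_{\gamma'})\le2\log R+C$. The same bound holds for $\phi(y_\gamma,y_{\gamma'})$. Consequently,
\[
\phi(x_{\gamma'},\gamma y_{\gamma'})\le4\log R+C .
\]
Fix $\gamma'$. A ball of radius $4\log R+C$ has volume $\CO(R^{4d})$, and the points $\gamma y_{\gamma'}$, for $\gamma\in\Gamma$, are uniformly separated. This gives the required count. \qed

\section{The lower bound for the entropy}\label{sec_proofs}

\subsection{Proof of Theorem \ref{thm_two_sets}}

We may assume that $\lambda$ is large and that both sets have positive volume. Let $c_\nu=\sprod\psi{g_\nu}$, so that $\norm c_{\ell^2}=1$. For $i=1,2$, define
\[
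\kappa_i=\frac{h^{\frac d2+\frac14+\frac\eps3}}{|E_i|},\qquad
\CW_i=\{\nu:|c_\nu|>\kappa_i\},\qquad B_i=B_{\CW_i}.
\]
By \eqref{eq_frame}, $(1-B_i)\psi=\sum_{\nu\notin\CW_i}c_\nu g_\nu$. Theorem \ref{thm_transfer}, with $\eps/3$ in place of $\eps$, applies to this sum and to $E_i$. Lemma \ref{lem_comparison}, with $S=S_\lambda$ and $\Pi=\one_{E_i}$, then gives
\begin{equation}\label{eq_mass}
\int_{E_i}|\psi|^2\le\sprod{B_i\psi}{\psi}+Ch^{\frac\eps{15n}}.
\end{equation}

The large coefficients are few, in the sense that $\sum_{\nu\in\CW_i}|c_\nu|\le\kappa_i^{-1}\sum_\nu|c_\nu|^2=\kappa_i^{-1}$. By Proposition \ref{prop_dispersive} and the hypothesis on the volumes,
\[
|\sprod{UB_1\psi}{B_2\psi}|\le\frac{Ch^{n/2}}{\kappa_1\kappa_2}=C\,|E_1|\,|E_2|\,h^{-\frac d2-\frac{2\eps}3}\le Ch^{\eps/3}.
\]
Lemma \ref{lem_uncertainty} and \eqref{eq_U} yield $\sprod{B_1\psi}\psi+\sprod{B_2\psi}\psi\le1+Ch^{\eps/3}$. Together with \eqref{eq_mass}, this proves the theorem. \qed

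\subsection{Proof of Theorem \ref{thm_entropy}}

We may assume that $\eps\le1$. For $s\ge0$, let
\[
E(s)=\{x\in M:|\psi(x)|^2>\lambda^s\}\qquad\text{and}\qquad f(s)=\int_{E(s)}|\psi|^2 .
\]
Then $|E(s)|\le\lambda^{-s}$, and by Fubini's theorem
\[
-H(\psi)\le\int_M|\psi|^2\log_+|\psi|^2=\log\lambda\int_0^\infty f(s)\,ds .
\]
Put $s_0=d/2+\eps$. For $0\le s\le s_0$, Theorem \ref{thm_two_sets} applied to $E(s)$ and $E(s_0-s)$ gives $f(s)+f(s_0-s)\le1+o(1)$, uniformly in $s$. For $s\ge s_0$, the same theorem applied to $E(s)$ and $M$, with $\eps/2$ in place of $\eps$, gives $f(s)=o(1)$ uniformly. Finally, $f(s)=0$ for $s\ge n$ and $\lambda$ large, because $\norm\psi_{L^\infty}^2\le C\lambda^{n-1}$ \cite{Sog88}. Hence
\[
\int_0^\infty f(s)\,ds\le\frac{s_0}2+o(1)\le\frac{n-1}4+\eps
\]
for $\lambda$ large enough. This is the entropy bound. The $L^p$ bounds follow from \eqref{eq_jensen}, since $1-p/2>0$ when $0<p<2$. \qed

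\end{document}
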